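\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Sym}{\operatorname{Sym}}

\title[Automorphisms preserving no web]{Automorphisms of rational manifolds with positive entropy and no invariant web}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every even dimension at least four we construct a smooth projective rational variety with an automorphism of positive entropy which preserves no fibration, foliation or distribution, even after iteration and after passing to a finite cover. These automorphisms do not come from tori, and they are not factors of products of dynamical systems of smaller dimension. For rational manifolds of even dimension, this solves a strong form of a problem of Oguiso and Truong.
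\end{abstract}

\maketitle

\section{Introduction}

All varieties are defined over $\CC$. Let $M$ be a smooth projective variety and let $f$ be an automorphism of $M$. A subvariety of $M$, or of a space on which $f$ acts naturally, is \emph{periodic} if it is invariant under $f^m$ for some $m\geq 1$. A \emph{web} of rank $r$ on $M$, where $0<r<\dim M$, is an irreducible closed subvariety
$$W\subset \Gr(r,T_M)$$
of the Grassmann bundle such that $W\to M$ is surjective and generically finite. Thus a web is a finitely multivalued algebraic distribution. No integrability is required. Recall that $f$ is \emph{primitive} if it preserves no dominant rational map $M\dashrightarrow B$ with $0<\dim B<\dim M$. An automorphism without periodic webs is primitive, and so are all lifts of its iterates to finite covers.

Oguiso and Truong \cite[Problem 1.1]{OT15} asked for rational manifolds, and for Calabi--Yau manifolds, with primitive automorphisms of positive entropy; see also \cite[Problem 1.1]{Og14}. The point is to find dynamics that does not come from lower dimension. This problem accounts for much of the interest in the Ueno--Campana threefold, which was proved to be unirational by Catanese, Oguiso and Truong \cite{COT14} and rational by Colliot-Th\'el\`ene \cite{CT15}.

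The rational examples in the literature, beyond dimension two, are of two kinds. The Ueno--Campana threefold and the threefold of \cite{OT15} are resolutions of quotients of abelian varieties (see \cite{COV15}, \cite{Me17} for their analogues in dimensions four and five). As Bedford, Cantat and Kim point out \cite[1.5.2]{BCK14}, automorphisms obtained in this way preserve foliations; the examples without invariant foliation in \cite{BCK14} are only pseudo-automorphisms. The examples of Oguiso \cite{Og19}, which exist in every even dimension, are Hilbert schemes of points of surfaces, and they become products on a finite cover. So both kinds have periodic webs. We show that there is a third kind.

\begin{theorem}\label{main1}
For every $n\geq 2$ there are a smooth projective rational variety $X$ of dimension $2n$ and Picard number $17$, and an automorphism $f$ of $X$ of topological entropy $n\log(9+4\sqrt5)$, with the following properties.
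\begin{enumerate}
\item $f$ has no periodic web.
\item Let $Y$ be a smooth projective variety with a dominant rational self-map $g$, and let $\pi:Y\dashrightarrow X$ be dominant and generically finite, with $\pi\circ g=f^m\circ\pi$ for some $m\geq1$. Then $g$ is primitive and $\kappa(Y)=-\infty$. In particular, $Y$ is not an abelian, Calabi--Yau or hyperk\"ahler variety.
\item No iterate of $f$ preserves an algebraic family of irreducible subvarieties of dimension $e$, $0<e<2n$, which covers $X$. In particular, there is no equivariant dominant rational map
$$(Y_1\times\dots\times Y_k,\ g_1\times\dots\times g_k)\dashrightarrow (X,f^m),$$
where the $g_i$ are dominant rational self-maps and $\dim Y_i<2n$ for all $i$.
\end{enumerate}
\end{theorem}

We deduce this from a general statement. Note that a Poisson structure on a surface $S$ is the same thing as a section of $-K_S$.

\begin{theorem}\label{main2}
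Let $S$ be a smooth projective rational surface, let $0\neq\sigma\in H^0(S,-K_S)$, and let $\Gamma\subset{\rm Aut}(S)$ be a finitely generated group which fixes $\sigma$ and contains an element of positive entropy. Let $n\geq2$. Then there is a smooth projective family $\cX\to\Delta$ of generically symplectic Poisson manifolds over a disc, with central fibre the Hilbert scheme $X_0=S^{[n]}$, such that:
\begin{enumerate}
\item the action of $\Gamma$ on $X_0$ extends to a fibrewise Poisson action on $\cX$;
\item every fibre $X_t$ is rational;
\item if $f\in\Gamma$ has entropy $\log\lambda$ on $S$, then it has entropy $n\log\lambda$ on $X_t$;
\item for all but countably many $t$, no element of $\Gamma$ of positive entropy has a periodic web on $X_t$.
\end{enumerate}
\end{theorem}

We claim no novelty for the manifolds $X_t$. Poisson deformations of $S^{[n]}$ in the direction of the exceptional divisor were constructed by Hitchin \cite{Hi12}, and deformations of $S^{[n]}$ were realized as Hilbert schemes of noncommutative surfaces by Nevins and Stafford \cite{NS07} and by Rains \cite{Ra25}. Our construction is a version of Kaledin's twistor deformation \cite{Ka08}, \cite{Na08}. What is new is the dynamics, and above all assertion (4).

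The idea is as follows. The deformation is canonical, so it carries the automorphisms along. The periodic webs on $S^{[n]}$ can be listed, and each of them is branched along the exceptional divisor. This divisor does not survive the deformation, and we show that, as a result, the webs do not survive either.

The method says nothing about odd dimensions.

\section{Proof of Theorem (\ref{main2})}

We use the Gromov--Yomdin theorem, that the entropy of an automorphism is the logarithm of its spectral radius on cohomology, and the invariance of dynamical degrees under equivariant generically finite maps \cite{DN11}. We also use three results about an automorphism $f$ of positive entropy of a smooth projective surface $S'$.
\begin{itemize}
\item[(A)] There are only finitely many periodic irreducible curves, and they have negative self-intersection \cite[Section 4.1]{Ca14}.
\item[(B)] The periodic points are Zariski dense \cite[Theorem 1.1]{Xi15}.
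\item[(C)] If $f$ preserves a singular holomorphic foliation, then it is a Kummer example \cite[Section 3]{CF03}. In particular, there are an abelian surface $A$ with an automorphism and an equivariant dominant rational map $A\dashrightarrow S'$.
\end{itemize}

The following observation will be used several times. Let $\pi:Y\dashrightarrow M$ be dominant and generically finite, with $\pi\circ g=f^m\circ\pi$. Suppose that $g$ preserves a distribution $V$ of rank $r$, $0<r<\dim Y$, on a dense open subset of $Y$. Then the closure of the image of $y\mapsto d\pi(V_y)$ is a periodic web of $f$. This applies in particular to the tangent spaces of the fibres of an invariant fibration.

In this section, $f$ denotes an element of $\Gamma$ of positive entropy, as well as the automorphisms it induces. Let $C_f\subset S$ be the union of the periodic curves of $f$. It contains the zero locus of $\sigma$, which is non-empty because $S$ is rational.

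\begin{lemma}\label{surface}
$f$ has no periodic web on $S$. In particular, $H^0(S,T_S)=0$.
\end{lemma}

\begin{proof}
Let $W$ be a web invariant under $f^m$, and let $S'$ be the minimal resolution of its normalization. Then $f^m$ lifts to an automorphism of $S'$ of positive entropy, which preserves the foliation given by the tautological line field. By (C) there is an equivariant dominant rational map $\pi:A\dashrightarrow S$ from an abelian surface.

The rational $2$-form $\pi^*(\sigma^{-1})$ is invariant. Since $A$ contains no curve of negative self-intersection, this form has no poles, by (A). Hence it is also regular on a blow-up $A'$ of $A$ on which $\pi$ is a morphism. But $\sigma^{-1}$ has a pole of order $a\geq1$ along some curve of $S$. Along a curve of $A'$ which dominates it with ramification index $e$, the pull-back has a pole of order $ae-e+1\geq1$. This is a contradiction.

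If $H^0(S,T_S)\neq0$, then an eigenvector of $f_*$ in this space defines an invariant web.
\end{proof}

Let $\rho:X_0=S^{[n]}\to\Sym^nS$ be the Hilbert--Chow morphism and let $E$ be its exceptional divisor, which is irreducible. At a point $\{x_1,\dots,x_n\}$ of $X_0\setminus E$ the tangent space is $\bigoplus_iT_{x_i}S$. For $0<k<n$, the subspaces
$${\rm (I)}\quad \bigoplus_{i\in I}T_{x_i}S,\qquad I\subset\{1,\dots,n\},\quad |I|=k,$$
define a web $W_k$ on $X_0$. A small loop around a general point of $E$ interchanges two of the points $x_i$. Hence it has non-trivial monodromy on $W_k$.

\begin{lemma}\label{central}
\begin{enumerate}
\item Every periodic prime divisor of $f$ on $X_0$ other than $E$ consists of subschemes which meet $C_f$.
\item The only periodic webs of $f$ on $X_0$ are $W_1,\dots,W_{n-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The complement of the diagonals in $S^n$ is an \'etale Galois cover of $X_0\setminus E$. So we may work on $S^n$, with the diagonal action of $f$.

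(1) Let $Z\subset S^n$ be a periodic prime divisor. It dominates $S^{n-1}$ under one of the $n$ projections, say the one forgetting $x_1$. Over a periodic point $y$ in a suitable dense open subset of $S^{n-1}$, the fibre of $Z$ is a periodic curve, so it lies in $C_f\times\{y\}$. These fibres are Zariski dense in $Z$ by (B). Hence $Z\subset C_f\times S^{n-1}$.

(2) Let $W$ be a periodic web on $S^n$, and write $T_{S^n}=T_1\oplus\dots\oplus T_n$. We claim that, for each $i$, one of the two conditions
$${\rm (II)}\quad V\supset T_i,\qquad\quad V\subset\bigoplus_{j\neq i}T_j$$
holds for all $V\in W$. This implies that $W$ is one of the distributions (I).

We may take $i=1$. Let $U\subset S^n$ be a dense open set over which $W$ is finite and \'etale. Let $y\in S^{n-1}$ be a periodic point such that $S\times\{y\}$ meets $U$, and let $W_y$ be an irreducible component of $W|_{S\times\{y\}}$ which dominates $S$. Some iterate of $f$ fixes $y$ and preserves $W_y$. It acts on the field $F=\CC(W_y)$, and semilinearly on the $F$-vector spaces
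$$T=T_S\otimes F,\qquad Q=T_y(S^{n-1})\otimes_{\CC}F.$$
The tautological subspace $V\subset T\oplus Q$ is stable. By Lemma (\ref{surface}), $T$ has no stable line. On the other hand, $Q$ has a complete flag of stable subspaces, since the differential at $y$ can be triangularized.

Suppose that $V\not\supset T$. Then $V\cap T=0$, so $V$ embeds in $Q$ and has a complete stable flag. So does its projection to $T$, which is therefore zero. Thus one of the conditions (II) holds on $W_y$. By (B), the union of the $W_y$ is Zariski dense in $W$. Since both conditions are closed and $W$ is irreducible, the claim follows.
\end{proof}

The Poisson structure $\sigma\oplus\dots\oplus\sigma$ on $X_0\setminus E$ extends to a Poisson structure $\tau_0$ on $X_0$ \cite{Bo98}. It is non-degenerate at the subschemes which do not meet the zero locus of $\sigma$ \cite{Be83}. The group $\Gamma$ preserves $\tau_0$ and $E$. We have
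$${\rm (III)}\quad H^i(X_0,\cO)=0\ \ (i>0),\qquad H^0(X_0,T_{X_0})=0.$$
The first equality holds because $\Sym^nS$ has rational singularities and $H^i(S^n,\cO)=0$. For the second, a vector field on $X_0$ lifts to the complement of the diagonals in $S^n$ and extends to $S^n$ by Hartogs' theorem. So it vanishes by Lemma (\ref{surface}).

Let $a(E)\in H^1(X_0,\Omega^1)$ be the Atiyah class of $\cO(E)$. It is represented by $d\log g_{ij}$, where the $g_{ij}$ are transition functions.

\begin{proposition}\label{deformation}
There is a Poisson deformation $(\cX,\tau)\to\Delta$ of $(X_0,\tau_0)$, to which the action of $\Gamma$ extends fibrewise, whose Kodaira--Spencer class at $0$ is
$$\xi=\tau_0(a(E))\in H^1(X_0,T_{X_0}).$$
\end{proposition}

\begin{proof}
By (III), the Kuranishi family of $X_0$ is universal. Relative bivector fields on this family are represented by a linear space over its base, and the Jacobi identity defines a closed analytic subspace of that linear space. Its germ $(P,0)$ at $\tau_0$ is therefore the base of a universal Poisson deformation $\cX_P\to P$. The germ $P$ may be singular or non-reduced. By universality, $\Gamma$ acts on $P$ and on the germ of $\cX_P$ along $X_0$.

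By (III) and the exponential sequence, $\cO(E)$ extends to a line bundle $\mathcal L$ on this germ, unique up to isomorphism. In particular, $\gamma^*\mathcal L\simeq\mathcal L$ for all $\gamma\in\Gamma$. Let $g_{ij}$ be transition functions of $\mathcal L$. The relative vector fields
$$\xi_{ij}=g_{ij}^{-1}\{g_{ij},\,\cdot\,\}$$
form an additive cocycle. They preserve the Poisson bracket, being locally Hamiltonian. Gluing by the automorphisms $1+\varepsilon\xi_{ij}$, where $\varepsilon^2=0$, we obtain a Poisson deformation over $P\times{\rm Spec}\,\CC[\varepsilon]$ which extends $\cX_P$. Its isomorphism class depends only on that of $\mathcal L$. Its classifying map has the form $u\mapsto u+\varepsilon v(u)$, where $v$ is a derivation of $\cO_{P,0}$. Since classifying maps are unique, $v$ commutes with $\Gamma$.

Embed $P$ in a smooth germ and lift $v$ to a holomorphic vector field there. The lift preserves the ideal of $P$. Hence its integral curve through $0$ is a morphism $c:(\CC,0)\to(P,0)$, given by
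$$c^*u=\sum_{k\geq0}(v^ku)(0)\,\frac{t^k}{k!}.$$
This formula shows that $\gamma\circ c=c$ for all $\gamma\in\Gamma$.

Let $\cX$ be the pull-back of $\cX_P$ by $c$. Its Kodaira--Spencer class is that of the cocycle $\xi_{ij}|_{X_0}$, namely $\xi$. Over a small disc $\Delta$, the finitely many generators of $\Gamma$ extend to fibrewise Poisson automorphisms of $\cX$. By (III), a fibrewise automorphism which is the identity on $X_0$ is the identity to all orders along $X_0$, and hence everywhere. So the extensions satisfy the relations of $\Gamma$.
\end{proof}

Every line bundle on $X_0$ extends to $\cX$ after shrinking $\Delta$, again by (III). If its first cohomology group vanishes, its sections extend too. Hence a morphism $\varphi:X_0\to\PP^M$ with $H^1(X_0,\varphi^*\cO(1))=0$ extends to $\cX$. In particular, we may assume that $\cX\to\Delta$ is projective. Taking a sufficiently ample embedding $\Sym^nS\subset\PP^M$, we also obtain a morphism
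$${\rm (IV)}\quad \Phi:\cX\to\PP^M,\qquad \Phi|_{X_0}=\rho.$$

\begin{proposition}\label{rational}
After shrinking $\Delta$, every fibre $X_t$ is rational.
\end{proposition}

\begin{proof}
Since $S\neq\PP^2$, it is a blow-up of a Hirzebruch surface. So there is a morphism $S\to\PP^1$ with general fibre $F\simeq\PP^1$, which has a section $\Sigma$ with $\Sigma^2\geq0$. It induces
$$h_0:X_0\to\Sym^n\PP^1=\PP^n,$$
with general fibre $(\PP^1)^n$ and with the section $\Sigma^{[n]}$. The group $H^1(X_0,h_0^*\cO(1))$ is the invariant part of $H^1(S^n,\cO(F)^{\boxtimes n})$, which is zero because $H^1(S,\cO(F))=0$. So $h_0$ extends to a family of morphisms $h_t:X_t\to\PP^n$.

The submanifold $\Sigma^{[n]}$ is the zero scheme of the natural section of the rank $n$ tautological bundle $\cO_S(\Sigma)^{[n]}$. Its normal bundle is therefore the direct image of $\cO_\Sigma(\Sigma)\boxtimes\cO$ under the finite map $\Sigma\times\Sigma^{[n-1]}\to\Sigma^{[n]}$, and has no first cohomology. By Kodaira's stability theorem \cite{Ko63}, $\Sigma^{[n]}$ deforms to a submanifold of $X_t$. For small $t$, this submanifold is a section of $h_t$.

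Since $(\PP^1)^n$ is rigid, for small $t$ the fibres of $h_t$ over a non-empty Euclidean open set are isomorphic to $(\PP^1)^n$. Hence the generic fibre $G$ of $h_t$ is a form of $(\PP^1)^n$ over $K=\CC(\PP^n)$, and it has a $K$-point. So $G$ is the twist of $(\PP^1)^n$ by a Galois cocycle with values in the stabilizer of $(\infty,\dots,\infty)$ in ${\rm PGL}_2^n\rtimes\mathfrak S_n$. This stabilizer preserves $\AAA^n$ and acts on it by affine transformations. By Hilbert's Theorem 90, every cocycle with values in the affine group is trivial. Hence $G$ contains $\AAA^n_K$ as an open subset, and $X_t$ is rational.
\end{proof}

From now on $\Delta$ is fixed. Choose distinct points $x_1,\dots,x_{n-1}\in S\setminus C_f$ and set
$$\ell=\rho^{-1}(2x_1+x_2+\dots+x_{n-1})\simeq\PP^1.$$
Then $E\cdot\ell=-2$, and $\tau_0$ is non-degenerate along $\ell$. The next lemma is the precise sense in which $E$ does not survive.

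\begin{lemma}\label{nodivisor}
Let $\cX'\to\Delta'$ be the base change of $\cX$ by a non-constant holomorphic map of discs $s\mapsto t(s)$ with $t(0)=0$. Let $\cD\subset\cX'$ be an analytic subset of pure codimension one. Suppose that $\cD\cap X_0\subset E$ in a neighbourhood of $\ell$. Then $\cD\cap\ell=\emptyset$.
\end{lemma}

\begin{proof}
Identify the fibres $X_t$ with $X_0$ by a smooth trivialization. For small $t$, the form $\omega_t=\tau_t^{-1}$ is closed and holomorphic on a fixed neighbourhood of $\ell$. We may choose the trivialization so that the $(1,0)$-forms of $X_t$ are locally spanned by $dz_j\pm t\,\xi(z_j)+O(|t|^2)$. Here the $z_j$ are holomorphic coordinates on $X_0$, and $\xi$ stands for a Dolbeault representative of the Kodaira--Spencer class. The $(1,1)$-component of $\omega_t$ with respect to $X_0$ is then $\pm t\,\xi\lrcorner\,\omega_0+O(|t|^2)$. By Proposition (\ref{deformation}), $\xi\lrcorner\,\omega_0$ represents $\pm a(E)$ near $\ell$. Since $E\cdot\ell\neq0$, we obtain
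$${\rm (V)}\quad \int_\ell\omega_t=bt+O(|t|^2),\qquad b\neq0.$$

Suppose that there is a point $y\in\cD\cap\ell$. As $\dim\rho(E)=2n-2$, there is a linear subspace $\Lambda\subset\PP^M$ of codimension $2n-2$ which contains the point $\rho(\ell)$ and meets $\rho(E)$ in a finite set. Pull back (IV) to $\cX'$ and set
$$R=\cD\cap\Phi^{-1}(\Lambda).$$
Since $\dim\cD=2n$, the dimension of $R$ at $y$ is at least $2$. Moreover $R\cap\overline N\subset\ell$ for a small tubular neighbourhood $N$ of $\ell$ in $X_0$. After shrinking $\Delta'$, the set $R$ does not meet $\partial N\times\Delta'$. Hence $R\cap(N\times\Delta')$ is proper over $\Delta'$.

This set has a component of dimension at least $2$ through $y$, which cannot lie in $X_0$. So for every small $s$ the projective manifold $X_{t(s)}$ contains a compact curve $C$ lying in $N$. In $H_2(N,\ZZ)$ we have $[C]=a[\ell]$, and $a\neq0$ because $X_{t(s)}$ is K\"ahler. A holomorphic $2$-form vanishes on $C$, so $\int_\ell\omega_{t(s)}=0$ for all small $s$. This contradicts (V).
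\end{proof}

\begin{proposition}\label{noweb}
For all but countably many $t\in\Delta$, the automorphism $f$ has no periodic web on $X_t$.
\end{proposition}

\begin{proof}
It suffices to consider webs of a fixed rank $r$ which are invariant under a fixed iterate $g=f^m$. Suppose that they exist for uncountably many $t$.

\emph{Step 1. We put the webs in a family.} The relative Hilbert scheme of $\Gr(r,T_{\cX/\Delta})$ is a countable disjoint union of analytic spaces which are proper over $\Delta$. The fixed locus of $g$ in it is a closed analytic subset. Each of its countably many irreducible components maps either to a point or onto $\Delta$. Hence some component contains a web and maps onto $\Delta$.

Choose a holomorphic arc in this component which starts over $t=0$ and does not stay over $t=0$. It gives a base change $\cX'\to\Delta'$ as in Lemma (\ref{nodivisor}), and a flat family of $g$-invariant subschemes of the Grassmann bundles. By flatness, all these subschemes have dimension $2n$ and the same positive degree over the corresponding fibre of $\cX'$. So the total space of the family maps onto $\cX'$. Let $\cW$ be the union of those of its irreducible components which map onto $\cX'$, with the reduced structure. Then $\cW$ is $g$-invariant and of pure dimension $2n+1$, and $\cW\to\cX'$ is proper and generically finite.

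The central fibre $\cW_0$ has dimension $2n$ and maps onto $X_0$. Its components which dominate $X_0$ are periodic webs. By Lemma (\ref{central}), $r=2k$ is even, and $W_k$ is the only such component.

\emph{Step 2. No horizontal branch divisor meets $\ell$.} Let $\cB\subset\cX'$ be the image of the set of points at which $\cW\to\cX'$ is not a local isomorphism. It is a nowhere dense $g$-invariant analytic subset, and $\cW$ is a finite unramified covering over its complement. Let $\cD$ be the union of the components of $\cB$ of codimension one which are not fibres of $\cX'\to\Delta'$.

Then $\cD\cap X_0$ is a union of periodic prime divisors of $X_0$. By Lemma (\ref{central}) and the choice of $\ell$, it is contained in $E$ near $\ell$. Hence $\cD\cap\ell=\emptyset$ by Lemma (\ref{nodivisor}). After shrinking $\Delta'$, we therefore find an open neighbourhood $\cN$ of $\ell$ in $\cX'$ with two properties. First, $\cN$ is diffeomorphic over $\Delta'$ to $N\times\Delta'$, where $N$ is a tubular neighbourhood of $\ell$ in $X_0$. Second, $\cB$ has codimension at least two in $\cN\setminus X_0$.

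\emph{Step 3. We compare the monodromies.} Since $N$ is simply connected, the fundamental group of $\cN\setminus(X_0\cup\cB)$ is identified with that of $\Delta'\setminus\{0\}$. So after a further base change $s=u^e$, for which we keep the same notation, the covering $\cW$ is trivial over $\cN\setminus(X_0\cup\cB)$. The part of $\cW$ over this set is dense in $\cW|_{\cN}$. Hence $\cW|_{\cN}$ is the union of the closures of the sheets, and each of these closures is a proper modification of the manifold $\cN$.

A proper modification of a manifold is an isomorphism outside an analytic subset of codimension at least two of that manifold. Such a subset does not contain the hypersurface $N$. Consequently, there is a nowhere dense analytic subset $T\subset N$ such that, over $N\setminus T$, the set $\cW_0$ is a finite union of graphs of holomorphic sections of the Grassmann bundle. Enlarge $T$ so that it contains $E\cap N$ and the images of the components of $\cW_0$ other than $W_k$. Then the covering $W_k$ is trivial over $N\setminus T$.

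But $N\setminus T$ contains a small loop around a general point of $E\cap N$, and this loop has non-trivial monodromy on $W_k$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem (\ref{main2})]
Assertions (1) and (2) are Propositions (\ref{deformation}) and (\ref{rational}). The structure $\tau_t$ is generically symplectic for small $t$, because $\tau_0$ is. Assertion (4) follows from Proposition (\ref{noweb}), as $\Gamma$ is countable. Finally, the action of an element of $\Gamma$ on $H^*(X_t,\ZZ)$ does not depend on $t$, and hence neither does its entropy. On $X_0$ this entropy equals that of the diagonal action on $S^n$, which is $n\log\lambda$. This proves (3).
\end{proof}

\section{Proof of Theorem (\ref{main1})}

We apply Theorem (\ref{main2}) to a surface found by Blanc \cite{Bl08}; see also \cite[Section 8.3.2]{CD20}. Let $C\subset\PP^2$ be a smooth cubic and let $p_1,p_2,p_3\in C$ be general points. For each $i$, let $p_{i1},\dots,p_{i4}$ be the four other points of $C$ whose tangent lines pass through $p_i$. Let $S$ be the blow-up of $\PP^2$ at these $15$ distinct points, and let $D\in|-K_S|$ be the strict transform of $C$.

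A general line through $p_i$ has a unique involution which fixes its two other intersection points with $C$. These involutions define an automorphism $\iota_i$ of $S$. It fixes $D$ pointwise, and it interchanges the exceptional curve over $p_{ij}$ with the strict transform of the line through $p_i$ and $p_{ij}$. Let $\sigma$ be a section of $-K_S$ with divisor $D$.

\begin{lemma}\label{blanc}
Each $\iota_i$ fixes $\sigma$, and $f=\iota_1\iota_2\iota_3$ has entropy $\log(9+4\sqrt5)$.
\end{lemma}

\begin{proof}
The involution $\iota_i$ multiplies $\sigma^{-1}$ by a constant. It fixes the residue of $\sigma^{-1}$ along $D$, because it fixes $D$ pointwise. So the constant is $1$.

Let $L$ be the class of a line, and let $E_i$, $E_{ij}$ be the exceptional classes. Set
$$F_i=L-E_i,\qquad \beta_{ij}=2E_{ij}-F_i,\qquad \alpha_i=\frac12\sum_j\beta_{ij}=2E_i+\sum_jE_{ij}-2L.$$
Then $\iota_i^*$ fixes $K_S$, $F_i$ and the ten classes $E_k$, $E_{kj}$ with $k\neq i$. It changes the sign of the four classes $\beta_{ij}$. These four classes are mutually orthogonal, with $\beta_{ij}^2=-4$ and $L\cdot\beta_{ij}=-1$. Hence $\iota_i^*L=L-\alpha_i$, and
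$$\iota_i^*\alpha_i=-\alpha_i,\qquad \iota_i^*\alpha_k=\alpha_k+2\alpha_i\quad(k\neq i).$$
So the characteristic polynomial of $f^*$ on the span of $\alpha_1,\alpha_2,\alpha_3$ is $(x+1)(x^2-18x+1)$. By the Hodge index theorem, $f^*$ has at most one eigenvalue of modulus greater than $1$ on $H^2(S,\CC)$. Hence its spectral radius is $9+4\sqrt5$.
\end{proof}

Take $\Gamma=\langle\iota_1,\iota_2,\iota_3\rangle$ in Theorem (\ref{main2}), and let $X=X_t$ for a value of $t$ as in its assertion (4). Then $X$ is rational, and its Picard number is $b_2(S^{[n]})=b_2(S)+1=17$. The automorphism $f$ of $X$ has the required entropy and satisfies Theorem (\ref{main1})(1).

\begin{corollary}\label{covers}
The pair $(X,f)$ satisfies Theorem (\ref{main1})(2).
\end{corollary}

\begin{proof}
The map $g$ is primitive by the observation at the beginning of Section 2. The rational $2n$-form $\Omega=(\tau_t^n)^{-1}$ is $f$-invariant, and it has a pole because $X$ is rational. As in the proof of Lemma (\ref{surface}), it follows that $\pi^*\Omega$ is not regular on $Y$.

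Suppose that $H^0(Y,kK_Y)\neq0$ for some $k\geq1$, and let $\eta$ be an eigenvector of $g^*$ in this space. The rational function $\eta/(\pi^*\Omega)^k$ is non-constant, and $g^*$ multiplies it by a constant. Its level sets define a $g$-invariant distribution of rank $2n-1$. This gives a periodic web on $X$, a contradiction.
\end{proof}

The last assertion holds for any automorphism of positive entropy without periodic webs. The use of jets in the proof follows Pillay and Ziegler \cite{PZ03}, and the statement is a geometric form of a dichotomy of Chatzidakis and Hrushovski; see \cite{CH08}.

We need the nef reduction of a nef class $\theta\in N^1(B)_{\mathbb R}$ on a normal projective variety $B$ (\cite[Theorem 2.1]{BCE02}; see \cite{Le15} for real coefficients). This is an almost holomorphic fibration $B\dashrightarrow Q$, unique up to birational equivalence, with two properties: $\theta$ is numerically trivial on its general fibres, and every irreducible curve of $\theta$-degree zero through a very general point is contracted.

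\begin{proposition}\label{families}
The pair $(X,f)$ satisfies Theorem (\ref{main1})(3).
\end{proposition}

\begin{proof}
Suppose that there is such a family. Replacing $f$ by an iterate, we may assume that the family is parametrized by an $f$-invariant irreducible closed subvariety of the Chow variety of $X$. Let $B$ be the normalization of this subvariety. Let $I\subset B\times X$ be the incidence variety, which is irreducible, and let $p:I\to B$ and $q:I\to X$ be the projections. Then $f$ acts biregularly on $B$ and on $I$.

If $q$ is generically finite, the tangent spaces of the members of the family form an invariant web. So the general fibre $B_x=q^{-1}(x)\subset B$ has dimension $d>0$. Note that $d<\dim B$, because $e<2n$. Let $\mu\geq1$ be the spectral radius of $f^*$ on $N^1(B)_{\mathbb R}$.

Assume first that $\mu=1$. The rational map $x\mapsto[B_x]$ from $X$ to the Chow variety of $B$ is equivariant and non-constant. Since $f$ is primitive, it is generically finite onto its image. Let $H$ be very ample on $B$. The condition that $B_x$ meets a given linear space of codimension $d+1$ is a hyperplane condition in Chow coordinates. Hence the divisor class $A=q_*(p^*H^{d+1})$ on $X$ is big. For an ample class $H_X$ on $X$, the numbers
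$$(f^k)^*A\cdot H_X^{2n-1}=p^*\big((f^k)^*H\big)^{d+1}\cdot q^*H_X^{2n-1}$$
grow at most polynomially in $k$, because $\mu=1$. Since $A$ is big, this contradicts the positivity of the entropy of $f$.

Assume now that $\mu>1$. By the Perron--Frobenius theorem there is a nef class $\theta\neq0$ on $B$ with $f^*\theta=\mu\theta$. To a general point $(b,x)\in I$ associate the $k$-th infinitesimal neighbourhood of $x$ in the member $b$. This defines an equivariant rational map over $X$ from $I$ to a Grassmann bundle of quotients of the jet bundle of $X$, whose fibre at $x$ is $\cO_{X,x}/\mathfrak m_x^{k+1}$. An irreducible subvariety is determined by its formal germ at a point. So, by noetherianity, this map is generically finite onto its image for large $k$.

Let $I'$ be the closure of its graph, and let $J$ be the pull-back to $I'$ of the Pl\"ucker line bundle. Then $f$ acts biregularly on $I'$ and $f^*J\simeq J$. Moreover, $J$ is nef and big on every component of a general fibre $I'_x$. The intersection number
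$$p^*\theta\cdot J^{d-1}\cdot I'_x$$
is both preserved and multiplied by $\mu$ under $f$, so it is zero. By the Hodge index theorem, the nef class $\theta$ is then numerically trivial on every component of $B_x$.

Let $B\dashrightarrow Q$ be the nef reduction of $\theta$. It is equivariant by uniqueness, and $\dim Q>0$ because $\theta\neq0$. The composite $I\dashrightarrow Q$ contracts the components of a very general fibre of $q$. Hence it factors through a variety $X'$ whose function field is the algebraic closure of $\CC(X)$ in $\CC(I)$. It also contracts the general fibres of $p$, whose images in $X'$ have dimension $e>0$. Thus $X'\dashrightarrow Q$ is an invariant fibration with $0<\dim Q<2n$, on an equivariant generically finite cover of $X$. This contradicts Corollary (\ref{covers}).

Finally, suppose that there is an equivariant dominant rational map from a product $Y_1\times\dots\times Y_k$ with $\dim Y_i<2n$ for all $i$. For some $i$, the images of the general slices parallel to $Y_i$ have positive dimension. These images form a covering family of the kind we have just excluded.
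\end{proof}

This completes the proof of Theorem (\ref{main1}).

\end{document}
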